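\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[a4paper, total={6in, 8in}]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{setting}{Setting}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\rr}{\mathbf{r}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\Vdm}{Vdm}

\begin{document}

\title{Relative counting bounds with applications to Landau Hamiltonians with sign-changing potentials}
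\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A compactly supported potential splits a Landau level into a cluster of eigenvalues. The asymptotics of this cluster is well understood for potentials of one sign. We determine it for potentials that change sign. The eigenvalues fall above and below the level in the proportion in which the equilibrium measure of the support charges the positive and the negative part of the potential. This holds for every Landau level in every even dimension. In the plane we obtain a remainder that is polylogarithmic in the main term. The proof applies a counting inequality, similar in form to the relative perturbation bounds of Jirak and Wahl, to Lagrange polynomials at weighted Fekete points.
\end{abstract}

\tableofcontents

\section{Introduction}

The Landau Hamiltonian is the basic model of a charged particle in a constant magnetic field. In the plane, with field strength $b>0$, its spectrum consists of the Landau levels $b,3b,5b,\dots$, each of infinite multiplicity. A bounded potential $V$ with compact support $K$ splits a level $\Lambda$ into a cluster of eigenvalues. One asks for the numbers $N_+(y)$ and $N_-(y)$ of eigenvalues in the cluster that lie above $\Lambda+y$ and below $\Lambda-y$, as $y\downarrow0$. If $V\geq0$ is bounded away from zero on some disc, then Raikov and Warzel \cite{RW} and Melgaard and Rozenblum \cite{MR} found that
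\begin{equation}\label{eq:RW}
N_+(y)\sim\Phi(y):=\frac{|\log y|}{\log|\log y|}.
\end{equation}
The shape of $K$ enters only at the next order. Under mild regularity assumptions, Filonov and Pushnitski \cite{FP} (see also \cite{Par}) showed that the distances $E_n^+$ of the eigenvalues from $\Lambda$ satisfy
\begin{equation}\label{eq:FP}
(n!\,E_n^+)^{1/n}\to\rho:=\frac b2\capa(K)^2,
\end{equation}
where $\capa$ is the logarithmic capacity. Both results depend on monotonicity in $V$. For potentials of variable sign, Pushnitski and Rozenblum \cite{PR} showed that already the leading term depends on the geometry. Beyond special configurations, the problem of finding this term has, to our knowledge, remained open.

We solve this problem. Let $K_\pm$ be the supports of the positive and the negative part of $V$, and let $\omega$ be the equilibrium measure of $K$, that is, the harmonic measure seen from infinity. Subject to a weak regularity condition, we prove that
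\begin{equation}\label{eq:intro:main}
\frac{N_\pm(y)}{\Phi(y)}\to\omega(K_\pm)\qquad\text{whenever }\omega(K_+\cap K_-)=0.
\end{equation}
The size of $V$, the field and the level play no role. The hypotheses hold automatically when $V$ is positive on finitely many Jordan domains, negative on finitely many others, and continuous on each. The condition in \eqref{eq:intro:main} cannot be dropped, even for smooth radial potentials. In dimension $2d$ the same law holds with the Monge--Amp\`ere equilibrium measure. For planar Lipschitz geometries we obtain the much more precise formula
\begin{equation}\label{eq:intro:rem}
N_\pm(y)=\omega(K_\pm)\,\nu+O(\log^2\nu),\qquad\text{where }\ (e\rho/\nu)^\nu=y,\ \ \nu>e\rho.
\end{equation}
It allows sign changes along the boundary, and it contains the extension of \eqref{eq:FP} to both sides of the level.

The eigenvalues to be counted are as small as $1/n!$, while the negative part of $V$ is a perturbation of order one. Jirak and Wahl \cite{JW23} met a similar obstacle for the small eigenvalues of empirical covariance operators. Their idea is to measure a perturbation in units of the unperturbed operator and to ask only for an entrywise bound $x$ on the resulting coefficients. Such a bound suffices once a spectral sum, the relative rank, is at most $1/(3x)$. Our proof has two steps. First, we prove a counting inequality under a condition of the same form, in which any suitably normalised system of vectors may replace the eigenbasis. Second, we find systems in which the relative coefficients are small, although the perturbation is not. They consist of Lagrange polynomials at Fekete points with a slight bias against one of the two signs. The bias moves few points, and Fekete points are distributed according to $\omega$.

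For potentials with power-like decay, the clusters obey a semiclassical law in which the two signs decouple \cite{Rai}. For compact support, Luecking's theorem \cite{Lue} shows that the compression of a non-zero $V$ to the lowest level has infinite rank, but it gives no rate. The work closest to ours is \cite{PR}. There, one side of the cluster is shown to be finite if one sign is encircled by the other, and bounds and examples are given for other arrangements. For related results on Dirac operators see \cite{BM}, and for perturbations of the magnetic field see \cite{RT}.

Several of our tools are borrowed. The normalisation by a resolvent is that of the relative Weyl inequality in \cite{JW20,JW23}. The reduction to Toeplitz operators in Theorem \ref{thm:reduction} is a variant of those in \cite{RW,PR}. Weighted Fekete points are classical \cite{ST}, and their equidistribution in several variables is a theorem of Berman, Boucksom and Witt Nystr\"om \cite{BBW}. Their Lagrange polynomials were used together with concentration operators in \cite{LOC}. Our discrepancy estimate follows the approach of Blatt \cite{Bla} and Totik \cite{Tot}, and uses a construction going back to Widom \cite{Wid}.

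\subsection*{Notation}

For a bounded self-adjoint operator $T$ and $y>0$, let $n_\pm(y;T)$ be the dimension of the spectral subspace of $\pm T$ for $(y,\infty)$. It is the largest dimension of a subspace on which $\pm\langle Tu,u\rangle>y\|u\|^2$ for $u\neq0$. We write $W_\pm=\max(\pm W,0)$. For a compact set $L\subset\C^d$, let $L^h$ be its closed $h$-neighbourhood and $\|f\|_L=\sup_L|f|$. The open ball of radius $h$ around $z$ is $B(z,h)$.

Let $L\subset\C^d$ be bounded with non-empty interior. Its Green function $g_L$ is the upper semicontinuous regularisation of
\[
\sup\{u:\ u\text{ plurisubharmonic on }\C^d,\ u\leq\log^+|z|+O(1),\ u\leq0\text{ on }L\}.
\]
The equilibrium measure $\omega_L$ is $(dd^cg_L)^d$, normalised to mass one. It is carried by $\overline L$. For $d=1$ these are the Green function with pole at infinity and the harmonic measure at infinity. We refer to \cite{Kli,Ran}. Constants $c,C>0$ may depend on the fixed data, but not on $y$, $n$ or $h$.

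\section{Relative perturbation bounds}\label{sec:bounds}

This section contains two abstract results, which are proved in Section \ref{sec:proofs:bounds}. Let $\Sigma_+$ and $\Sigma_-$ be positive trace class operators on a Hilbert space, and put
\[
T=\Sigma_+-\Sigma_-,\qquad\Sigma=\Sigma_++\Sigma_-.
\]

\begin{definition}
Let $\lambda_1\geq\lambda_2\geq\dots$ be the eigenvalues of $\Sigma$. The relative rank at level $y>0$ is
\[
\rr(y)=\sum_{k\geq1}\frac{\lambda_k}{\lambda_k+y}.
\]
\end{definition}

This is the sum $\sum_k\lambda_k/|\lambda-\lambda_k|$ from \cite{JW23}, taken at $\lambda=-y$.

\begin{definition}
Vectors $v_1,\dots,v_k$ form a positive system of size $k\geq0$ if
\[
\langle\Sigma_+v,v\rangle\geq\sum_j|a_j|^2\qquad\text{for all }v=\sum_ja_jv_j.
\]
Its relative coefficients at level $y$ are $\bar\eta_{jl}=\langle(\Sigma_-+y)v_j,v_l\rangle$. Negative systems are defined by exchanging $\Sigma_+$ and $\Sigma_-$.
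\end{definition}

If the $v_j$ are eigenvectors of $\Sigma_+$, divided by the square roots of their eigenvalues, then the $\bar\eta_{jl}$ are the coefficients of \cite{JW23} for the perturbation $\Sigma_-+y$. By the Cauchy--Schwarz inequality, it is enough to bound the diagonal ones.

\begin{thm}\label{thm:count}
Let $x,y>0$. Suppose that there are a positive system of size $k_+$ and a negative system of size $k_-$, and that $|\bar\eta_{jl}|\leq x$ for all relative coefficients of both at level $y$. If
\begin{equation}\label{eq:rank:cond}
\rr(y)\leq1/(3x),
\end{equation}
then
\begin{equation}\label{eq:count}
0\leq n_\pm(y;T)-k_\pm\leq2\big(\rr(y)-k_+-k_-\big)+5x\,\rr(y)^2.
\end{equation}
\end{thm}

Thus two systems that nearly exhaust the relative rank determine both counting functions. The upper bound does not follow from the lower one by comparing $T$ with $\Sigma$. To see why, take $\Sigma_\pm=\frac12u_\pm\otimes u_\pm$ with $u_\pm=(1,\pm\varepsilon)$. Then $\Sigma$ has eigenvalues $1,\varepsilon^2$, and $T$ has eigenvalues $\pm\varepsilon$. So $n_+(y;T)+n_-(y;T)=2$ and $n_+(y;\Sigma)=1$ for $\varepsilon^2<y<\varepsilon<1$.

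The second result says that the coupling of an isolated eigenvalue to the rest of the spectrum is small in the relative sense. Let $H_0$ be self-adjoint on an $L^2$ space, and let $\Lambda$ be an isolated point of its spectrum, with eigenprojection $P$. For a bounded function $W$, let $T_W=PWP$, acting on the range of $P$. Let $V$ be bounded and real with $|V|^{1/2}(H_0-i)^{-1}$ compact, and put $H=H_0+V$. Fix $\delta>0$ such that $\Lambda\pm\delta$ are not in the spectrum of $H$ and $\Lambda$ is the only spectral point of $H_0$ in $[\Lambda-3\delta,\Lambda+3\delta]$. Let $N_+(y)$ and $N_-(y)$ count the eigenvalues of $H$, with multiplicity, in $(\Lambda+y,\Lambda+\delta)$ and $(\Lambda-\delta,\Lambda-y)$. Another choice of $\delta$ changes them by a bounded amount.

\begin{thm}\label{thm:reduction}
For $0<y<\delta/2$, we have
\[
n_\pm(2y;T_{V\mp|V|/2})-C\leq N_\pm(y)\leq n_\pm(y;T_{V\pm|V|/2})+C.
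\]
\end{thm}

\section{Applications to Landau Hamiltonians: equilibrium measure and capacity}\label{sec:app}

We identify $\mathbb R^{2d}$ with $\C^d$ through $z_j=x_j+iy_j$. For $b_1,\dots,b_d>0$, let
\[
H_0=\sum_{j=1}^d\Big(-i\partial_{x_j}+\frac{b_j}2y_j\Big)^2+\Big(-i\partial_{y_j}-\frac{b_j}2x_j\Big)^2.
\]
Every constant magnetic field of full rank has this form in suitable orthonormal coordinates. We fix a Landau level $\Lambda$ and put
\[
Q=\Big\{q\in\mathbb N_0^d:\sum_jb_j(2q_j+1)=\Lambda\Big\},\qquad\kappa=|Q|.
\]
For $d=1$ we have $\kappa=1$ and write $b=b_1$. The potential $V$ is real, bounded and compactly supported. By Rellich's theorem, $|V|^{1/2}(H_0-i)^{-1}$ is then compact. Put
\[
K=\supp V,\qquad K_\pm=\supp V_\pm.
\]
Let $\Omega_\pm$ be the open set of points that have a neighbourhood on which $\pm V$ has a positive essential infimum, and let $\Omega=\Omega_+\cup\Omega_-$. For continuous $V$, we simply have $\Omega_\pm=\{\pm V>0\}$.

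\begin{setting}[General potentials]\label{set:general}
The set $\Omega$ is non-empty and, with $\omega=\omega_K$,
\[
\text{(i)}\quad g_\Omega=g_K,\qquad\qquad\text{(ii)}\quad\omega(K_+\cap K_-)=0.
\]
\end{setting}

Condition (i) excludes parts of the support that are visible from infinity but are not approached by $\Omega$ in the sense of potential theory. Condition (ii) says that $V$ has a definite sign near $\omega$-almost every point. Both are easy to verify.

\begin{proposition}\label{prop:auto}
\begin{itemize}
\item[(a)] If every point of $K$ is an endpoint of an open segment in $\Omega$, then (i) holds.
\item[(b)] Let $d=1$ and $V=0$ almost everywhere outside $\Omega\neq\emptyset$. If $\Omega$ has finitely many components, each bounded by finitely many disjoint Jordan curves, then (i) and (ii) hold.
\end{itemize}
\end{proposition}

For the remainder estimates we need quantitative assumptions, but only near the outer boundary.

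\begin{setting}[Planar Lipschitz geometry]\label{set:plane}
Let $d=1$. Let $D$ be the union of the closures of finitely many bounded, simply connected Lipschitz domains $D_i$, these closures being disjoint. Write $\partial D=\Gamma_+\cup\Gamma_-$, where $\Gamma_\pm$ are finite (possibly empty) unions of non-degenerate closed arcs and $S=\Gamma_+\cap\Gamma_-$ is finite. Put $s(z)=\min(1,\dist(z,S))$, with $s=1$ if $S=\emptyset$. Suppose that $V=0$ outside $D$, and that there are $c_0\in(0,1]$ and $\sigma\geq0$ such that
\begin{equation}\label{eq:lens}
\pm V(z)\geq c_0\dist(z,\partial D)^\sigma\quad\text{for a.e.\ }z\in D\text{ with }\dist(z,\Gamma_\pm)<c_0s(z).
\end{equation}
\end{setting}

In the rest of $D$ the potential is an arbitrary bounded function. Since $\partial D\subset K\subset D$, the sets $K$ and $D$ have the same equilibrium measure $\omega$ and the same capacity. Moreover, $\omega(K_\pm)=\omega(\Gamma_\pm)$.

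\subsection{Limit theorem}

\begin{thm}\label{thm:main}
In Setting \ref{set:general}, we have for every Landau level
\[
\lim_{y\downarrow0}\frac{N_\pm(y)}{\Phi(y)^d}=\frac{\kappa}{d!}\,\omega(K_\pm).
\]
\end{thm}

For $V\geq0$ this is the formula of \cite{RW,MR}. In general, the total number $N_++N_-$ has the same asymptotics as for $|V|$. The two signs therefore do not cancel. They share out a fixed supply of eigenvalues.

\subsection{Remainder estimates}

Let $\rho=b\capa(K)^2/2$. For $0<y<1$, let $\nu=\nu(y)>e\rho$ be the solution of $(e\rho/\nu)^\nu=y$. Then $\nu(y)\sim\Phi(y)$.

\begin{thm}\label{thm:plane}
In Setting \ref{set:plane}, we have for every Landau level, as $y\downarrow0$,
\[
N_\pm(y)=\omega(\Gamma_\pm)\,\nu(y)+O\big(\log^2\nu(y)\big).
\]
If $S=\emptyset$, then the remainder is $O(\log\nu(y))$.
\end{thm}

Let $E_1^\pm\geq E_2^\pm\geq\dots$ be the distances from $\Lambda$ of the eigenvalues of the cluster above and below $\Lambda$, respectively.

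\begin{corollary}\label{cor:individual}
In Setting \ref{set:plane}, put $\omega_\pm=\omega(\Gamma_\pm)$. For each sign with $\omega_\pm>0$, we have
\[
\log E_n^\pm=-\frac n{\omega_\pm}\log\frac{n}{e\rho\,\omega_\pm}+O(\log^3n).
\]
In particular, $n\,(E_n^\pm)^{\omega_\pm/n}\to e\rho\,\omega_\pm$.
\end{corollary}

For $\omega_+=1$ the last limit is \eqref{eq:FP}. In general, either side of the cluster determines both its share of the harmonic measure and the capacity of the whole support.

At the lowest level we can also perturb the magnetic field. Variable signs are natural here, since a non-zero perturbation without flux must have them.

\begin{corollary}\label{cor:magnetic}
Let $d=1$ and $\Lambda=b$, and let $\beta$ be real, bounded and compactly supported. Theorems \ref{thm:main} and \ref{thm:plane} hold for the Schr\"odinger operator with magnetic field $b+\beta$ and potential $V$, if $V$ is replaced by $V+\beta$ in the hypotheses and in the definitions of $K$, $K_\pm$ and $\Omega_\pm$.
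\end{corollary}

\begin{remark}
We do not know whether the remainders in Theorem \ref{thm:plane} are optimal. We also do not treat magnetic perturbations at higher levels.
\end{remark}

\subsection{Examples}

\begin{example}[A tilted disc]
Let $V=\operatorname{Re}z-a$ on the unit disc and $V=0$ outside, with $|a|<1$. Setting \ref{set:plane} applies with $\sigma=1$ and $\rho=b/2$. We get
\[
N_+(y)=\frac{\arccos a}{\pi}\,\nu(y)+O\big(\log^2\nu(y)\big).
\]
The share is that of the boundary arc on which $V>0$, not that of the area.
\end{example}

\begin{example}[A bump and a well]
Let $k,l\geq1$ be integers and $D=\{|z-1|^k|z+1|^l\leq\varepsilon\}$. For small $\varepsilon$, this set has two smooth components. Let $V$ be a positive constant on the one containing $1$ and a negative constant on the other. Since $(k+l)g_D=\log^+(|z-1|^k|z+1|^l/\varepsilon)$, we get
\[
N_+(y)=\frac{k}{k+l}\,\nu(y)+O(\log\nu(y)),\qquad\rho=\frac b2\,\varepsilon^{2/(k+l)},
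\]
whatever the two constants are.
\end{example}

\begin{example}[The polydisc]
Let $V$ be the restriction to the unit polydisc of a real polynomial that does not vanish identically on the torus $\{|z_1|=\dots=|z_d|=1\}$. Then $\omega$ is the Haar measure of this torus, and Setting \ref{set:general} applies by Proposition \ref{prop:auto}(a). For $d\geq2$, the leading term thus ignores the sign of $V$ on almost all of the boundary.
\end{example}

\begin{example}[Condition (ii) is needed]\label{ex:nolimit}
For $d=1$, there is a radial $V\in C_c^\infty$ which satisfies (i) and for which $N_+(y)/\Phi(y)$ has lower limit $0$ and upper limit at least $1$. It is constructed in Section \ref{sec:additional}.
\end{example}

\section{Proofs of the perturbation bounds}\label{sec:proofs:bounds}

\subsection{Proof of Theorem \ref{thm:count}}

Put
\[
A_\pm=(\Sigma+y)^{-1/2}\Sigma_\pm(\Sigma+y)^{-1/2}.
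\]
These operators are positive, and $\tr A_++\tr A_-=\rr(y)$. Since $\pm T-y=2\Sigma_\pm-(\Sigma+y)$ is congruent to $2A_\pm-I$, we have
\begin{equation}\label{eq:half}
n_\pm(y;T)=n_+(1/2;A_\pm).
\end{equation}
If $v=\sum_ja_jv_j$ lies in the span of the positive system, then
\[
\langle(\Sigma_-+y)v,v\rangle\leq x\Big(\sum_j|a_j|\Big)^2\leq xk_+\langle\Sigma_+v,v\rangle.
\]
For $w=(\Sigma+y)^{1/2}v$ this gives $\|w\|^2\leq(1+xk_+)\langle A_+w,w\rangle$. The $v_j$ are linearly independent, so $A_+$ has $k_+$ eigenvalues that are at least $1/(1+xk_+)$. The same holds with $-$ in place of $+$. Hence
\[
\frac{k_+}{1+xk_+}+\frac{k_-}{1+xk_-}\leq\rr(y).
\]
By \eqref{eq:rank:cond}, it follows that $xk_\pm\leq1/2$, and then that $k_++k_-\leq3\rr(y)/2$. In particular, the eigenvalues just found are at least $2/3$, and \eqref{eq:half} gives $n_\pm(y;T)\geq k_\pm$.

The next $n_+(y;T)-k_+$ eigenvalues of $A_+$ exceed $1/2$. Therefore
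\[
\frac{n_+(y;T)-k_+}2\leq\rr(y)-\frac{k_+}{1+xk_+}-\frac{k_-}{1+xk_-}\leq\rr(y)-k_+-k_-+x(k_+^2+k_-^2).
\]
The last term is at most $9x\rr(y)^2/4$. This proves \eqref{eq:count} for $n_+$, and the case of $n_-$ is symmetric.\qed

\subsection{Proof of Theorem \ref{thm:reduction}}

It suffices to treat $N_+$, since $N_-$ corresponds to the pair $(-H_0,-V)$. Put
\[
R=(\Lambda+\delta-H_0)^{-1},\qquad R_H=(\Lambda+\delta-H)^{-1},\qquad w=|V|^{1/2},\qquad J=\operatorname{sgn}V.
\]
The resolvent identity gives $R_H=R+RwMwR$ with $M=J+JwR_HwJ$. The operators $wR$ and $M-J$ are compact. By the spectral theorem,
\[
N_+(y)=n_+(y';R_H-\delta^{-1}),\qquad y'=\frac{y}{\delta(\delta-y)}\in\Big[\frac y{\delta^2},\frac{2y}{\delta^2}\Big].
\]
We have $R=\delta^{-1}$ on the range of $P$, and $R\leq(4\delta)^{-1}$ on its orthogonal complement. Write $u=\psi+u'$ with $\psi=Pu$. Then $wRu=\delta^{-1}w\psi+wRu'$ and
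\[
\langle(R_H-\delta^{-1})u,u\rangle=\langle(R-\delta^{-1})u',u'\rangle+\langle MwRu,wRu\rangle.
\]
By compactness, $|\langle(M-J)w\psi,w\psi\rangle|\leq\|w\psi\|^2/4$ for all $\psi$ in a fixed subspace of finite codimension. For such $\psi$ and $u'=0$, the form is at least $\delta^{-2}\langle T_{V-|V|/2}\psi,\psi\rangle$. This proves the lower bound.

For general $u'$, the form is at most
\[
\delta^{-2}\big\langle(M+\tfrac14)w\psi,w\psi\big\rangle-\frac3{4\delta}\|u'\|^2+(4\|M\|^2+\|M\|)\|wRu'\|^2.
\]
Since $wR$ is compact, the last two terms have a non-positive sum for $u'$ in a subspace of finite codimension. Hence, on a fixed subspace of finite codimension, the form is at most $\delta^{-2}\langle T_{V+|V|/2}\psi,\psi\rangle$. If it exceeds $y'\|u\|^2$ there, then $\psi\neq0$ and $\langle T_{V+|V|/2}\psi,\psi\rangle>y\|\psi\|^2$. This proves the upper bound.\qed

\section{Proofs of the asymptotic results}\label{sec:proofs:asymp}

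Let $W$ be one of the functions $V\pm|V|/2$. It has the sign of $V$ and is comparable to $V$ in size. Since $\Phi(2y)\sim\Phi(y)$ and $\nu(2y)=\nu(y)+O(1)$, Theorem \ref{thm:reduction} reduces Theorems \ref{thm:main} and \ref{thm:plane} to the same statements for $n_\pm(y;T_W)$. We will apply Theorem \ref{thm:count} with $\Sigma_\pm=T_{W_\pm}$.

We use $(b_j/2)^{1/2}z_j$ as new coordinates, and denote them again by $z_j$. Equilibrium measures are covariant under complex linear maps, so the statements are unaffected. For $d=1$, we now have $\rho=\capa(K)^2$.

\subsection{The Landau eigenspaces}

It is well known (see \cite{MR}) that the range of $P$ consists of the functions
\begin{equation}\label{eq:rep}
\psi=e^{-|z|^2/2}\sum_{q\in Q}\frac{(\bar z-\partial)^qf_q}{\sqrt{q!}},\qquad\|\psi\|^2=\sum_{q\in Q}\int|f_q|^2e^{-|z|^2}<\infty,
\end{equation}
with entire $f_q$. Put $\ell=\max_{q\in Q}|q|$. The next lemma contains all the estimates that we need from this representation. The exponent $\alpha$ is included for the sake of Corollary \ref{cor:magnetic}.

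\begin{lemma}\label{lem:landau}
For $0<h\leq1$, and for points $z$ and compact sets $L$ in a fixed ball, we have
\begin{align}
\|\psi\|_L&\leq Ch^{-\ell}\max_q\|f_q\|_{L^h},\label{eq:P1}\\
|f_q(z)|&\leq Ch^{-\ell-d}\|\psi\|_{L^2(B(z,h))}.\label{eq:P2}
\end{align}
Moreover, for some $\alpha\geq0$ and all $z\in\C^d$,
\begin{equation}\label{eq:P3}
\|\psi\|^2\leq C\sum_q\int|f_q|^2(1+|\zeta|)^\alpha e^{-|\zeta|^2},\qquad|f_q(z)|\leq C(1+|z|)^\alpha e^{|z|^2/2}\|\psi\|.
\end{equation}
\end{lemma}

\begin{proof}
Cauchy's estimates give \eqref{eq:P1}. The bounds \eqref{eq:P3} hold with $\alpha=0$, by \eqref{eq:rep} and the reproducing formula in the Fock space. For \eqref{eq:P2}, put $\Psi=e^{|z|^2/2}\psi$. If $f$ is entire, then $\bar\partial^q(\bar z-\partial)^{q'}f$ vanishes unless $q\leq q'$ componentwise, and it equals $q!f$ for $q=q'$. Distinct elements of $Q$ are not comparable, so $\bar\partial^q\Psi=\sqrt{q!}\,f_q$. All $\bar\partial$-derivatives of $\Psi$ of order $\ell+1$ vanish, and hence $\Delta^{\ell+1}\Psi=0$. Now \eqref{eq:P2} is the rescaled interior estimate for polyharmonic functions.
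\end{proof}

\begin{lemma}\label{lem:rank}
Let $\mathcal M$ be a closed subspace of the range of $P$, of codimension at most $m$, on which $\|\psi\|_K^2\leq\varepsilon\|\psi\|^2$. Then $\Sigma$ is trace class and $\rr(y)\leq m+C\varepsilon/y$.
\end{lemma}

\begin{proof}
An orthonormal basis $(e_i)$ of $\mathcal M$ satisfies $\sum_i|e_i(z)|^2\leq\varepsilon$ on $K$. Hence $\sum_i\langle\Sigma e_i,e_i\rangle\leq\varepsilon\int|W|$. The operator $\Sigma(\Sigma+y)^{-1}$ is bounded above both by $I$ and by $\Sigma/y$. We compute its trace using the first bound on $\mathcal M^\perp$ and the second on $\mathcal M$.
\end{proof}

\subsection{Weighted Fekete points}

Let $m=\binom{n+d}d$, and let $\Vdm(z_1,\dots,z_m)$ be the determinant of the monomials of degree at most $n$ at the points $z_1,\dots,z_m\in\C^d$.

\begin{lemma}\label{lem:fekete}
Let $L$ be compact with non-empty interior, let $O$ be open, and let $t>0$. There are nodes $z_1,\dots,z_m\in L$ with
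\begin{equation}\label{eq:almost:fekete}
|\Vdm(z_1,\dots,z_m)|\geq e^{-tm}\max_{L^m}|\Vdm|
\end{equation}
(the maximum being over all $m$-tuples in $L$) whose Lagrange polynomials $p_j$ satisfy $\|p_j\|_L\leq e^t$ for all $j$, and
\begin{equation}\label{eq:lagrange}
\|p_j\|_L\leq1,\qquad\|p_j\|_{L\setminus O}\leq e^{-t}\qquad\text{whenever }z_j\in O.
\end{equation}
\end{lemma}

\begin{proof}
The function $|\Vdm|\exp(-t\,\#\{j:z_j\in O\})$ is upper semicontinuous. Take a maximiser among $m$-tuples in $L$. Then \eqref{eq:almost:fekete} is clear. Replacing $z_j$ by $z\in L$ multiplies $\Vdm$ by $p_j(z)$. Maximality therefore gives $|p_j(z)|\leq\exp(t\mathbf 1_O(z)-t\mathbf 1_O(z_j))$.
\end{proof}

We use two known facts about bounded sets with non-empty interior.
\begin{itemize}
\item[(F1)] Let $L$ be compact. If nodes in $L$ satisfy \eqref{eq:almost:fekete} with $t=o(n)$, then their normalised counting measures converge weakly to $\omega_L$ as $n\to\infty$. This is the equidistribution of asymptotically Fekete points \cite{BBW}.
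\item[(F2)] If sets $L_k$ increase to $L$, or are compact and decrease to $L$, then $\omega_{L_k}\to\omega_L$ weakly. Indeed, $g_{L_k}\to g_L$ monotonically almost everywhere \cite[Chapter 5]{Kli}, and the Monge--Amp\`ere operator is continuous along such sequences \cite{BT}.
\end{itemize}

\subsection{Proof of Theorem \ref{thm:main}}

Fix $\varepsilon\in(0,1)$, and write $\Phi=\Phi(y)$. Note that $\Phi\log\Phi\sim|\log y|$.

\emph{The relative rank.} Let $\mathcal M$ consist of those $\psi$ for which all $f_q$ vanish to order $n$ at the origin. Its codimension is $\kappa\binom{n+d-1}d$. The Schwarz lemma in the ball of radius $\sqrt n$, together with \eqref{eq:P3} and \eqref{eq:P1}, gives $\|\psi\|_K^2\leq C^nn^{-n}\|\psi\|^2$ on $\mathcal M$. For $n=\lceil(1+\varepsilon)\Phi\rceil$ we have $C^nn^{-n}/y\to0$. Since $\varepsilon$ is arbitrary, Lemma \ref{lem:rank} yields
\begin{equation}\label{eq:rank:general}
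\rr(y)\leq(\kappa/d!+o(1))\,\Phi^d.
\end{equation}

\emph{Choice of a compact set.} If $\omega(K_+)=0$, we use the empty positive system. Suppose that $\omega(K_+)>0$. Since $\Omega\subset\Omega_+\cup K_-\subset K$, condition (i) shows that $\Omega_+\cup K_-$ has equilibrium measure $\omega$. By (ii) we have $\omega(\C^d\setminus K_-)=\omega(K_+)$, so $\Omega_+$ is non-empty. Exhaust $\Omega_+$ by compact sets and apply (F2) to the open set $\C^d\setminus K_-$. We obtain a compact set $L_+\subset\Omega_+$, with non-empty interior, such that
\[
\omega_{L_+\cup K_-}(L_+)>\omega(K_+)-\varepsilon.
\]
The sets $L_+$ and $K_-$ are disjoint. By (F2) again, we can fix $h>0$ so small that $L_+$ and $K_-^h$ are disjoint, $W\geq c$ almost everywhere on $L_+^h$, and
\[
\omega_L(L_+)>\omega(K_+)-\varepsilon\qquad\text{for }L=L_+\cup K_-^h.
\]

\emph{The positive system.} Apply Lemma \ref{lem:fekete} with this $L$ and with
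\[
O=\C^d\setminus K_-^h,\qquad n=\lfloor(1-\varepsilon)\Phi\rfloor,\qquad t=\sqrt n.
\]
For each $z_j\in L_+$ and $q\in Q$, let $\psi_{jq}$ be the function \eqref{eq:rep} with $f_q=p_j$ and all other components zero. By (F1), the number $k_+$ of these functions satisfies
\begin{equation}\label{eq:k:general}
k_+\geq(\omega(K_+)-\varepsilon)(1-\varepsilon)^d\,\frac\kappa{d!}\,\Phi^d
\end{equation}
for small $y$. If $\psi=\sum a_{jq}\psi_{jq}$, then $f_q(z_j)=a_{jq}$. Hence \eqref{eq:P2} gives
\[
\langle\Sigma_+\psi,\psi\rangle\geq c\max|a_{jq}|^2\geq cn^{-d}\sum|a_{jq}|^2.
\]
So the functions $Cn^{d/2}\psi_{jq}$ form a positive system.

By \eqref{eq:lagrange} and \eqref{eq:P1}, we have $\langle\Sigma_-\psi_{jq},\psi_{jq}\rangle\leq Ce^{-2\sqrt n}$. Since $L$ contains a ball and $\|p_j\|_L\leq1$, the Bernstein--Walsh inequality gives $|p_j(z)|\leq C^n(1+|z|)^n$. By \eqref{eq:P3}, it follows that
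\[
y\|\psi_{jq}\|^2\leq yC^nn!\leq y^{\varepsilon/2}\leq e^{-2\sqrt n}
\]
for small $y$. Thus all relative coefficients are bounded by $x=Cn^de^{-2\sqrt n}$.

\emph{Conclusion.} Exchanging the signs gives a negative system with the analogous properties. By \eqref{eq:rank:general}, we have $x\rr(y)\to0$ and $x\rr(y)^2\to0$. Theorem \ref{thm:count} yields
\[
k_\pm\leq n_\pm(y;T_W)\leq2\rr(y)-k_\pm-2k_\mp+o(1).
\]
Insert \eqref{eq:rank:general} and \eqref{eq:k:general}, and let $\varepsilon\to0$. Since $\omega(K_+)+\omega(K_-)=1$, the two bounds agree.\qed

\subsection{A discrepancy bound in the plane}

From now on we work in Setting \ref{set:plane}. Write $g=g_D$ and $\gamma=\capa(D)$, so that $\rho=\gamma^2$ and $g+\log\gamma=\int\log|\cdot-\zeta|\,d\omega(\zeta)$. A translation changes $H_0$ only by a gauge transformation. We may therefore assume that $\int\zeta\,d\omega=0$, which gives
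\begin{equation}\label{eq:green:inf}
g(z)=\log(|z|/\gamma)+O(|z|^{-2})\qquad\text{as }z\to\infty.
\end{equation}
Since $D$ is a finite union of non-degenerate continua, we have the standard estimates
\begin{equation}\label{eq:holder}
g(z)\leq C\dist(z,D)^{1/2},\qquad\omega(B(z,r))\leq Cr^{1/2}.
\end{equation}
The first is Beurling's estimate, and the second follows from it by Jensen's formula. We will also use the Bernstein--Walsh inequality $|p|\leq\|p\|_De^{ng}$ for polynomials of degree at most $n$. Put
\[
h=n^{-4},\qquad D'=D^{1/n^2}.
\]
Then $ng\leq C$ on $D'$. Throughout, $n$ is sufficiently large.

\begin{lemma}\label{lem:cheb}
There is a monic polynomial $F_0$ of degree $n$ with $\|F_0\|_{D'}\leq Cn^2\gamma^n$.
\end{lemma}

\begin{proof}
Fix points $\zeta_i\in D_i$. Choose integers $n_i$ with sum $n$ such that $\theta_i=n_i-n\omega(\partial D_i)$ lies in $[-1,1]$. The function
\[
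n(g+\log\gamma)+\sum_i\theta_i\log|z-\zeta_i|
\]
is harmonic outside $D$, and its conjugate has period $2\pi n_i$ around $D_i$. It therefore equals $\log|G|$ for a holomorphic function $G$ on $\C\setminus D$, which we normalise by $G=z^n+O(z^{n-1})$. On $D'\setminus D$ we have $|G|\leq C\gamma^n$. Let $F_0$ be the polynomial part of $G$ at infinity. For $z\in\partial D'$,
\[
F_0(z)=G(z)+\frac1{2\pi i}\oint\frac{G(\zeta)}{\zeta-z}\,d\zeta,
\]
where we integrate over curves that surround the $\overline{D_i}$ within distance $n^{-2}/2$. They can be chosen of bounded length, because $\partial D$ is Lipschitz. This gives the bound on $\partial D'$, and the maximum principle gives it on $D'$.
\end{proof}

\begin{lemma}\label{lem:disc}
Fix $\tau>0$. Let $z_1,\dots,z_n$ be the nodes of Lemma \ref{lem:fekete} for degree $n-1$, the set $L=D^h$, any open set $O$, and $t=\tau\log n$. Put $F=\prod_j(z-z_j)$ and $u=\log|F|-n(g+\log\gamma)$. Then
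\begin{equation}\label{eq:u}
-C\log n-\log^+\frac{n^{-5}}{\min_j|z-z_j|}\leq u(z)\leq C\log n\qquad\text{for all }z\in\C.
\end{equation}
Consequently, for every real $\phi\in C_c^\infty(\C)$,
\begin{equation}\label{eq:disc}
\Big|\sum_j\phi(z_j)-n\int\phi\,d\omega\Big|\leq C\|\Delta\phi\|_{L^1}\log n+Cn^{-9}\|\Delta\phi\|_{L^\infty}.
\end{equation}
The constants depend on $\tau$, but not on $O$.
\end{lemma}

\begin{proof}
Lagrange interpolation of $F_0-F$ gives $F=F_0-\sum_jF_0(z_j)p_j$. Hence $\|F\|_D\leq n^C\gamma^n$, and the upper bound follows from the Bernstein--Walsh inequality.

The same inequality, at infinity, bounds the leading coefficient $1/F'(z_j)$ of $p_j$ by $e^t\gamma^{1-n}$ in modulus. The partial fraction expansion of $1/F$ then gives
\[
|F(z)|\geq n^{-C}\gamma^n\min_j|z-z_j|.
\]
Since $ng\leq C$ on $D'$, this proves the lower bound on $D'$. On $\partial D'$ all nodes are at distance at least $n^{-2}/2$, so $u\geq-C\log n$ there. Outside $D'$ the function $u$ is harmonic, also at infinity, and the minimum principle completes the proof of \eqref{eq:u}.

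Finally, $\Delta u=2\pi(\sum_j\delta_{z_j}-n\omega)$. The left-hand side of \eqref{eq:disc} is therefore $|\int u\Delta\phi|/(2\pi)$. The $\log^+$ term in \eqref{eq:u} has integral at most $Cn\cdot n^{-10}$, and \eqref{eq:disc} follows.
\end{proof}

Let $\Theta=1$ if $S=\emptyset$, and $\Theta=\log n$ otherwise. Let $U=\{z\in\C:\dist(z,\Gamma_+)<c_0s(z)\}$. By Setting \ref{set:plane}, we have $W\geq0$ almost everywhere on $U$.

\begin{lemma}\label{lem:cutoff}
There is $\phi\in C_c^\infty(\C)$ with values in $[0,1]$ such that
\[
\int\phi\,d\omega\geq\omega(\Gamma_+)-C/n,\qquad\|\Delta\phi\|_{L^1}\leq C\Theta,\qquad\|\Delta\phi\|_{L^\infty}\leq Cn^4,
\]
and $B(z,c_0n^{-2}/4)\subset U$ whenever $\phi(z)>0$.
\end{lemma}

\begin{proof}
Let $\Gamma'=\{\zeta\in\Gamma_+:s(\zeta)\geq n^{-2}\}$. For each $k\geq0$, the part of $\Gamma'$ on which $2^{-k-1}<s\leq2^{-k}$ can be covered by at most $C$ discs $B(\zeta,c_0s(\zeta)/8)$ centred in that part. For $k\geq1$ this is because the part lies within $2^{-k}$ of the finite set $S$. At most $C\Theta$ discs are used in total.

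For each disc, take a rescaled cut-off function $\chi$ that equals $1$ on it and is supported in the doubled disc. Put $\phi=1-\prod(1-\chi)$. On a doubled disc, $s$ is within a factor $2$ of $s(\zeta)$. Hence the doubled discs have bounded overlap, and those that meet have comparable radii. So $|\Delta\phi|\leq Cs(\zeta)^{-2}$ on each of them, which gives both bounds on $\Delta\phi$.

We have $\phi=1$ on $\Gamma'$, and $\omega(\Gamma_+\setminus\Gamma')\leq C/n$ by \eqref{eq:holder}. If $\phi(z)>0$, then $B(z,c_0n^{-2}/4)\subset B(\zeta,c_0s(\zeta)/2)$ for some $\zeta\in\Gamma'$. The latter disc lies in $U$, since $s\geq s(\zeta)/2$ on it.
\end{proof}

\subsection{Proof of Theorem \ref{thm:plane}}

Here $Q$ has one element, and we write $f$ for $f_q$. Put $\vartheta(r)=(e\rho/r)^r$, so that $y=\vartheta(\nu)$. We have $(\log\vartheta)'(r)=-\log(r/\rho)$. Shifting the argument of $\vartheta$ by a fixed amount $a$ near $\nu$ thus changes its value by a factor of order $\nu^{-a}$.

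\emph{The relative rank.} Take the nodes of Lemma \ref{lem:disc} with $\tau=1$ and $O=\emptyset$. Let $\mathcal M$ consist of those $\psi$ for which $f$ vanishes at all $n$ nodes. On the circle $|z|=\sqrt n$, we have $|F|\geq n^{-C}n^{n/2}$ by \eqref{eq:u} and \eqref{eq:green:inf}, and $|f|\leq n^Ce^{n/2}\|\psi\|$ by \eqref{eq:P3}. We apply the maximum principle to the entire function $f/F$ and use $\|F\|_{D'}\leq n^C\gamma^n$. With \eqref{eq:P1}, this gives
\[
\|\psi\|_K^2\leq n^C\vartheta(n)\|\psi\|^2\qquad\text{on }\mathcal M.
\]
Take $n=\lceil\nu\rceil+a$ with a large fixed integer $a$. Lemma \ref{lem:rank} yields
\begin{equation}\label{eq:rank:plane}
\rr(y)\leq\nu+C.
\end{equation}

\emph{The positive system.} If $\Gamma_+=\emptyset$, we use the empty system. Otherwise let $n=\lfloor\nu\rfloor-a$, and take the nodes of Lemma \ref{lem:disc} for $O=\{\phi>0\}$, with $\phi$ from Lemma \ref{lem:cutoff}. The integer $a$ and the number $\tau$ are fixed below. For $z_j\in O$, let $\psi_j$ be the function \eqref{eq:rep} with $f=p_j$. By \eqref{eq:disc}, the number $k_+$ of these functions satisfies
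\begin{equation}\label{eq:k:plane}
k_+\geq\sum_j\phi(z_j)\geq\omega(\Gamma_+)\nu-C\Theta\log\nu.
\end{equation}

Let $\psi=\sum a_j\psi_j$, so that $f=\sum a_jp_j$. Choose $i$ with $|a_i|$ maximal, and note that $f(z_i)=a_i$. By \eqref{eq:lagrange}, we have $\|f\|_D\leq n|a_i|$, and so $\|f\|_{D'}\leq Cn|a_i|$. Cauchy's estimate gives $|f'|\leq Cn^3|a_i|$ within distance $n^{-2}/2$ of $D$. Since $\partial D$ is Lipschitz and $z_i\in D^h$, there is a disc $B(z',2h)\subset D$ with $|z'-z_i|\leq Ch$. As $h=n^{-4}$, we get $|f(z')|\geq|a_i|/2$. By Lemma \ref{lem:cutoff}, this disc lies in $U$, so \eqref{eq:lens} gives $W\geq ch^\sigma$ on $B(z',h)$. Now \eqref{eq:P2} yields
\[
\langle\Sigma_+\psi,\psi\rangle\geq ch^{\sigma+2\ell+2}|a_i|^2\geq n^{-C_1}\sum_j|a_j|^2,
\]
where $C_1$ is independent of $\tau$ and $a$. Hence the functions $n^{C_1/2}\psi_j$ form a positive system.

\emph{The relative coefficients.} By Lemma \ref{lem:cutoff}, the $h$-neighbourhood of $\supp W_-$ lies in $D^h\setminus O$. Thus \eqref{eq:lagrange} and \eqref{eq:P1} give
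\[
\langle\Sigma_-\psi_j,\psi_j\rangle\leq Cn^{8\ell-2\tau}.
\]
Next, $|p_j|\leq e^{ng}$ on $\C$. For $|z|^2\geq n/e$, we have $e^{2ng}\leq C|z|^{2n}\rho^{-n}$ by \eqref{eq:green:inf}. For $|z|^2\leq n/e$, the maximum principle then gives $e^{2ng}\leq C(n/e)^n\rho^{-n}$. By \eqref{eq:P3} and Stirling's formula,
\[
y\|\psi_j\|^2\leq n^{C_2}\,y/\vartheta(n)\leq Cn^{C_2-a},
\]
where $C_2$ is independent of $\tau$ and $a$. We fix $\tau$ and $a$ so large that all relative coefficients are at most $x=\nu^{-2}$ for small $y$.

\emph{Conclusion.} Exchanging the signs gives a negative system with the analogous properties. By \eqref{eq:rank:plane}, condition \eqref{eq:rank:cond} holds for small $y$, and $x\rr(y)^2\leq C$. Theorem \ref{thm:count} yields
\[
k_\pm\leq n_\pm(y;T_W)\leq2\nu-k_\pm-2k_\mp+C.
\]
Since $\omega(\Gamma_+)+\omega(\Gamma_-)=1$, it follows from \eqref{eq:k:plane} that $n_\pm(y;T_W)=\omega(\Gamma_\pm)\nu+O(\Theta\log\nu)$.\qed

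\section{Additional proofs and results}\label{sec:additional}

\begin{proof}[Proof of Proposition \ref{prop:auto}]
A connected planar set with more than one point is non-thin at each point of its closure \cite[Section 3.8]{Ran}. In (a), apply this to the segment inside its complex line. In (b), apply it to the components of $\Omega$. In both cases, a plurisubharmonic function that is non-positive on $\Omega$ is non-positive on $K$. This proves (i).

For (ii) in case (b), let $\Omega_\infty$ be the unbounded component of $\C\setminus K$. The harmonic measure $\omega$ has no atoms, and it is carried by the points accessible from $\Omega_\infty$. A point of $K_+\cap K_-$ lies on the boundaries of a component of $\Omega_+$ and of a component of $\Omega_-$, and it is accessible from both. For a given pair of components, at most two such points are also accessible from $\Omega_\infty$. Otherwise we could join three of them by a triod in each of three disjoint domains, and so embed the complete bipartite graph on $3+3$ vertices in the plane. Hence $\omega(K_+\cap K_-)=0$.
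\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:individual}]
For $y=E_n^\pm$ we have $N_\pm(y)<n\leq N_\pm(y/2)$. Theorem \ref{thm:plane} therefore gives $\nu(y)=n/\omega_\pm+O(\log^2n)$. Insert this into $\log y=-\nu\log(\nu/(e\rho))$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:magnetic}]
Put $\varphi=(2\pi)^{-1}\beta*\log|\cdot|$ and $\Psi=b|z|^2/4+\varphi$. In the gauge $(-\partial_y\Psi,\partial_x\Psi)$, the magnetic Laplacian is
\[
\mathcal D^*\mathcal D+b+\beta=\mathcal D\mathcal D^*-b-\beta,\qquad\mathcal D=-2ie^{-\Psi}\bar\partial e^{\Psi};
\]
see \cite{AC,RT}. The operator under study is thus $H_0'+(V+\beta)$ with $H_0'=\mathcal D^*\mathcal D+b$. Bounded functions with compact support are relatively compact with respect to $H_0'$. Hence $\mathcal D\mathcal D^*=\mathcal D^*\mathcal D+2b+2\beta$ has no essential spectrum below $2b$. As $\mathcal D\mathcal D^*$ and $\mathcal D^*\mathcal D$ have the same non-zero spectrum, $b$ is an isolated point of the spectrum of $H_0'$. So Theorem \ref{thm:reduction} applies.

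The corresponding eigenspace consists of the square-integrable functions $\psi=fe^{-\Psi}$ with $f$ entire. The function $\varphi$ is continuous, and $|\varphi|\leq C\log(2+|z|)$. After rescaling, the mean value inequality gives Lemma \ref{lem:landau} with $\ell=0$ and some $\alpha\geq0$. The proofs in Section \ref{sec:proofs:asymp} use no other estimates on the eigenspace.
\end{proof}

\begin{proof}[Construction for Example \ref{ex:nolimit}]
Let $\chi_k\geq0$ be smooth, radial, and positive exactly on the annulus $1-2^{-2k}<|z|<1-2^{-2k-1}$. Put
\[
V^{(k)}=\sum_{j=1}^k(-1)^j\varepsilon_j\chi_j,\qquad V=\lim_kV^{(k)},
\]
with $\varepsilon_j>0$ chosen inductively and so small that $V$ is smooth and $\|V\|_\infty<\delta/2$, where $\delta=b/2$. The equilibrium measure of $\supp V^{(k)}$ lives on its outermost circle. By Theorem \ref{thm:main}, the counting function $N_+^{(k)}$ of $V^{(k)}$ satisfies $N_+^{(k)}/\Phi\to1$ for even $k$, and $N_+^{(k)}/\Phi\to0$ for odd $k$.

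Choose $y_k\downarrow0$ such that this ratio is within $1/k$ of its limit on $(0,2y_k]$. Then choose the later $\varepsilon_j$ so small that $\|V-V^{(k)}\|_\infty\leq y_k/2$. This gives
\[
N_+^{(k)}(2y_k)\leq N_+(y_k)\leq N_+^{(k)}(y_k/2).
\]
Hence $N_+(y_k)/\Phi(y_k)$ tends to $1$ along even $k$ and to $0$ along odd $k$. Condition (i) holds, since $g_\Omega=g_K=\log^+|z|$. Condition (ii) fails, since $K_+\cap K_-$ is the unit circle.
\end{proof}

\end{document}
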